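\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}

\begin{document}

\title[Ancient solutions to anisotropic mean curvature flow]{Classification of noncompact convex ancient solutions to anisotropic mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
By a theorem of Brendle and Choi, a noncompact, strictly convex, noncollapsed ancient mean curvature flow in $\R^3$ is a bowl soliton. We solve the corresponding problem for anisotropic mean curvature flow, where there is no rotational symmetry and no known monotonicity formula. In every dimension, and for every smooth elliptic anisotropy, we prove that such a solution moves by translation. In $\R^3$, if the anisotropy is even, we prove that there is exactly one such solution for each nonzero velocity vector, up to translation.
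\end{abstract}
\maketitle

\section{Introduction}

We study ancient solutions of anisotropic mean curvature flow. This flow describes an interface, such as the boundary of a crystal, whose surface tension and mobility depend on its orientation. Suppose that for each $\nu \in S^n$ we are given a positive definite symmetric two-tensor $Q(\nu)$ on $\nu^\perp$, depending smoothly on $\nu$. Hypersurfaces $M_t \subset \R^{n+1}$ with outward normal $\nu$ and second fundamental form $h$ evolve by the flow if they move with velocity $-V\nu$, where
\begin{equation}
\label{flow}
V = Q^{ij}(\nu) \, h_{ij}.
\end{equation}
A smooth elliptic surface tension $\phi$ and a mobility $m>0$ give $Q = m \, D^2\phi$. If $Q$ is the metric $g$, we recover mean curvature flow.

For mean curvature flow, ancient solutions arise as models of singularities, and the noncollapsed ones are now well understood. Brendle and Choi \cite{BC1} proved that the bowl soliton is the only noncompact, strictly convex example in $\R^3$. Their work was extended to two-convex solutions in \cite{BC2}, to $\R^4$ by Choi and Haslhofer \cite{CH}, and to all dimensions by Bamler and Lai \cite{BL}. In particular, all noncompact, strictly convex, noncollapsed ancient mean curvature flows are translating solitons. These proofs start from Huisken's monotonicity formula \cite{Huisken} and from the symmetries of the round cylinder. Neither is available for a general $Q$.

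Our purpose is to classify the noncompact solutions in the anisotropic case. By a convex solution we mean a family of closed convex sets $\Omega_t$ with nonempty interior, whose boundaries $M_t$ are nonempty, smooth, and evolve by (\ref{flow}). It is ancient if it is defined for $t \in (-\infty,0]$. Following \cite{SW}, we call it noncollapsed if $V>0$ and there is an $\alpha>0$ such that each $x \in M_t$ lies on the boundary of a ball of radius $\alpha/V(x,t)$ contained in $\Omega_t$. Since $V$ is comparable to the mean curvature, this is the usual notion. Our first result holds in all dimensions and for all $Q$.

\begin{theorem}
\label{main.1}
Let $\Omega_t$ be a convex, noncollapsed ancient solution of (\ref{flow}) in $\R^{n+1}$. Assume that $\Omega_0$ is noncompact and contains no line. Then there is a vector $v \neq 0$ such that $M_t = M_0+tv$ for all $t$.
\end{theorem}

Note that a strictly convex set contains no line. In $\R^3$, we can determine the translating solutions as well.

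\begin{theorem}
\label{main.2}
Assume that $n=2$ and $Q(-\nu)=Q(\nu)$. For each $v \in \R^3 \setminus \{0\}$, there is a surface $\Sigma_v$ such that $\Sigma_v+tv$ is the boundary of a convex, noncollapsed solution of (\ref{flow}). This surface is unique up to translation.
\end{theorem}

We call $\Sigma_v$ the bowl with velocity $v$. Under the same assumptions, a theorem of Gage \cite{Gage} provides, for each unit vector $e$, a centrally symmetric convex body $W_e \subset e^\perp$ such that the cylinders $(-2t)^{\frac{1}{2}} W_e \times \R e$ form a solution. We obtain the following list.

\begin{corollary}
\label{list}
Assume that $n=2$ and $Q(-\nu)=Q(\nu)$. Up to translations in space and time, every noncompact, convex, noncollapsed ancient solution of (\ref{flow}) is one of the cylinders $(-2t)^{\frac{1}{2}} W_e \times \R e$ or one of the bowls $\Sigma_v+tv$.
\end{corollary}

Indeed, if $\Omega_0$ contains no line, we apply Theorems \ref{main.1} and \ref{main.2}. If $\Omega_0$ contains a line, then so does $\Omega_t$ for $t \leq 0$. The solution then splits, and Proposition \ref{planar} below identifies the cross-section.

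We now turn to earlier work. For $Q=g$, the uniqueness in Theorem \ref{main.2} is due to Wang \cite{Wang}; a different proof was given by Haslhofer \cite{Haslhofer}. For $n \geq 3$, uniqueness fails already when $Q=g$ (see \cite{Wang}, \cite{BL}). The theorem of Brendle and Choi was extended to certain isotropic fully nonlinear flows in \cite{CLV}. In the anisotropic case, the results known to us are essentially one-dimensional. Gage \cite{Gage} determined the limiting shape of convex curves. Bourni and Richards \cite{BR} classified convex ancient curves which lie in a strip. Cesaroni, Kr\"oner, and Novaga \cite{CKN} studied translators in the plane, and under a cylindrical symmetry assumption which reduces the problem to an ODE. We emphasize that noncollapsing is a hypothesis in our results. We do not study whether it is preserved by (\ref{flow}), and we do not classify compact solutions.

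Our method for proving uniqueness comes from \cite{BC1}. There, the failure of a rotational symmetry is measured by the associated Jacobi field. This error is shown to improve from one scale to the next along a neck, and the improvement is iterated from $t=-\infty$. The cap is handled by the maximum principle for a quotient of the Jacobi field and the speed. Having no rotations at our disposal, we use this scheme for the difference of two solutions. A quotient of a Jacobi field and the speed also appears in the proof of Theorem \ref{main.1}.

In Section \ref{estimates}, we prove curvature estimates for convex solutions. They are analogues of estimates of Haslhofer and Kleiner \cite{HK}.

In Section \ref{barrier}, we construct an explicit barrier for the quotient of a Jacobi field and the speed. This is the main new ingredient. The barrier is comparable to $|x|^2+V^{-2}$ and is valid on the whole hypersurface, so we need no information about the caps.

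In Section \ref{translation}, we prove Theorem \ref{main.1}. We combine the barrier with the local Harnack inequality for linear parabolic equations, much as a Lyapunov function is combined with a minorization condition in Harris' ergodic theorem (cf. \cite{HM}). The argument does not identify the blow-down, and it does not use a differential Harnack estimate.

In Section \ref{asymptotics}, we determine the shape at infinity of a translator in $\R^3$. In Section \ref{improvement}, we prove a Neck Improvement Theorem for pairs of translators, and deduce uniqueness.

Finally, in Section \ref{existence}, we construct the bowls as limits of expanding solutions which come out of thin cones. Lai \cite{Lai} obtained steady Ricci solitons from expanders in a similar way.

\section{Curvature estimates for convex solutions}
\label{estimates}

Fix $\Lambda \geq 1$ such that $\Lambda^{-1} g \leq Q \leq \Lambda g$. Unless stated otherwise, $c$ and $C$ are positive constants which depend only on $n$, $Q$, and $\alpha$. The symbol $\partial_t$ denotes differentiation along normal trajectories. On a convex solution we have $cV \leq |h| \leq CV$, and the sets $\Omega_t$ are decreasing in $t$.

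Since $Q^{ij} \nabla_i \nabla_j x = -V\nu$, each smooth function $F$ on $\R^{n+1}$ satisfies
\begin{equation}
\label{ambient}
(\partial_t - Q^{ij} \nabla_i \nabla_j) F = -Q^{ij} \, D^2F(e_i,e_j)
\end{equation}
on $M_t$. Taking $F = |x-p|^2$, we find
\begin{equation}
\label{balls}
B_r(p) \subset \Omega_s \quad \Longrightarrow \quad B_{\sqrt{r^2-2n\Lambda(t-s)}}(p) \subset \Omega_t
\end{equation}
for $0 \leq t-s < r^2/(2n\Lambda)$. If $M_t$ is written as the graph of a function $u$, then
\begin{equation}
\label{graph}
u_t = a^{ij}(Du) \, u_{ij},
\end{equation}
where $a^{ij}$ is smooth and positive definite.

\begin{lemma}
\label{interior}
Consider a convex solution defined on $[t-r^2,t]$. If $B_r(p) \subset \Omega_t$, $x \in M_t$, and $|x-p| \leq Kr$, then $|\nabla^m h|(x,t) \leq C(K,m) \, r^{-m-1}$ for all $m \geq 0$.
\end{lemma}

\textbf{Proof.}
We may assume $r=1$, $p=0$, $t=0$. Let $-\frac{1}{8n\Lambda} < s \leq 0$. If $2x \in \Omega_s$, then $B_{1/2}(x) \subset \Omega_s$ by convexity, and (\ref{balls}) places $x$ in the interior of $\Omega_0$. Hence $2x \notin \Omega_s$.

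Let $e=x/|x|$, and put $u(y,s) = \sup \{\lambda: y+\lambda e \in \Omega_s\}$ for $y \in B_1(0) \cap e^\perp$. This function is nonnegative and concave in $y$, and $u(0,s) \leq 2K$. Therefore $u \leq 4K$, and $|Du| \leq C(K)$ for $|y| \leq \frac{1}{2}$. On this set, equation (\ref{graph}) is uniformly parabolic. The interior H\"older estimate for the gradient (\cite{Lieberman}, Chapter XII) and Schauder theory give the assertion. \\

\begin{corollary}
\label{compactness}
Let $\Omega_t^j$, $t \in (-T,0]$, be convex solutions, where $0<T \leq \infty$. Suppose that the sets $\Omega_0^j$ contain a fixed ball, and that the $M_0^j$ meet a fixed compact set. Then a subsequence converges in $C_{\text{\rm loc}}^\infty$ to a convex solution on $(-T,0]$.
\end{corollary}

\textbf{Proof.}
The hypersurfaces are radial graphs about the center of the ball, and Lemma \ref{interior} gives local bounds for all derivatives. By (\ref{balls}), the limit has nonempty boundary at each time. \\

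In the rest of this section, and in Sections \ref{barrier} and \ref{translation}, $\Omega_t$ is a convex, noncollapsed ancient solution. We write
\[\rho = V^{-1}.\]

\begin{lemma}
\label{rho}
We have $|\nabla \rho| \leq C$. Moreover, if $s \leq t$, $y \in M_s$, and $x \in M_t$, then
\[\rho(y,s) \leq C \, \big( |x-y| + (t-s)^{\frac{1}{2}} + \rho(x,t) \big).\]
\end{lemma}

\textbf{Proof.}
Applying Lemma \ref{interior} to the interior ball at $x$ gives $|\nabla h| \leq CV^2$. Hence $|\nabla V| \leq CV^2$, which is the first statement.

For the second, let $B_r(p) \subset \Omega_s$ be the interior ball at $y$, where $r = \alpha\rho(y,s)$. We may assume $r \geq |x-y|$ and $r^2 \geq 4n\Lambda(t-s)$, for otherwise there is nothing to prove. Then $B_{r/2}(p) \subset \Omega_t$ and $|x-p| \leq 2r$. Lemma \ref{interior} implies $V(x,t) \leq C/r$. \\

After a translation and a parabolic rescaling, we assume that $0 \in M_0$ and $V(0,0)=1$. Lemma \ref{rho} then gives
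\begin{equation}
\label{rho.growth}
\rho(x,t) \leq C \, (1+|x|+|t|^{\frac{1}{2}}).
\end{equation}

\begin{proposition}
\label{blowdown}
For $t \leq -1$, we have $c \, |t|^{\frac{1}{2}} \leq \text{\rm dist}(0,M_t) \leq C \, |t|^{\frac{1}{2}}$. If $R_j \to \infty$, then a subsequence of the flows $R_j^{-1} \Omega_{R_j^2 t}$, $t<0$, converges in $C_{\text{\rm loc}}^\infty$ to a convex, noncollapsed solution. The limit contains the origin, and satisfies the same distance bounds and $V \geq c \, (|x|+|t|^{\frac{1}{2}})^{-1}$ for all $t<0$.
\end{proposition}

\textbf{Proof.}
Let $d(t) = \text{\rm dist}(0,M_t)$. The upper bound follows from (\ref{balls}), and holds for all $t \leq 0$. The function $d$ is locally Lipschitz. For almost every $t$, we have $-d'(t) = V(p,t)$, where $p \in M_t$ is a point closest to the origin. By (\ref{rho.growth}), $-d'(t) \geq c \, (1+|t|^{\frac{1}{2}})^{-1}$. Integration gives the lower bound. The remaining statements follow from Corollary \ref{compactness} and (\ref{rho.growth}). \\

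\section{A barrier for the linearized equation}
\label{barrier}

The linearization of (\ref{flow}) is the equation $\mathcal{J}u=0$, where
\[\mathcal{J}u = \partial_t u - Q^{ij} \nabla_i \nabla_j u - \beta^k \nabla_k u - Q^{ij} h_{ik} h_{jk} \, u.\]
Here $\beta^k = (\nabla_k^{S^n} Q)^{ij} \, h_{ij}$, so that $|\beta| \leq CV$. The flow is invariant under translations in time and space. Hence $\mathcal{J}V=0$, and $\mathcal{J} \langle \nu,e \rangle = 0$ for each fixed vector $e$. It follows that $\mathcal{J}(V\sigma) = V \, \D\sigma$ for every function $\sigma$, where
\[\D\sigma = \partial_t \sigma - Q^{ij} \nabla_i \nabla_j \sigma - (\beta^k + 2Q^{jk} \nabla_j \log V) \, \nabla_k \sigma.\]
The operator $\D$ has no term of order zero. By Lemma \ref{rho}, its drift is bounded by $CV$. This drift may be very large compared to $|t|^{-\frac{1}{2}}$. The point of the next result is that it can be absorbed by a multiple of $\rho$.

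\begin{proposition}
\label{Phi}
For each $s \leq -1$, there is a positive $C^2$ function $\Phi$, defined on $M_t$ for $t \in [s,0]$, such that
\[\D\Phi \geq 0, \qquad \D(\Phi^2) \geq 0, \qquad c \, |x|^2 \leq \Phi \leq C \, (|x|^2+|s|).\]
\end{proposition}

\textbf{Proof.}
Taking $\sigma=\rho$ in the identity $\mathcal{J}(V\sigma) = V \, \D\sigma$, we obtain $\D\rho = -\rho \, Q^{ij} h_{ik} h_{jk}$. Consequently,
\[-CV \leq \D\rho \leq -cV.\]
By (\ref{ambient}), $\D|x| \geq -C|x|^{-1}-CV$. On the set $\{|x| \geq \rho\}$, the right hand side is at least $-CV$. Hence, if $K_0 \geq 1$ is a sufficiently large constant, the function
\[y = |x| - K_0 \, \rho\]
satisfies $\D y \geq 0$ wherever $y>0$.

Recall that $|\nabla \rho|+|\nabla y| \leq C$, and that
\[\D(F(u)) = F'(u) \, \D u - F''(u) \, Q(\nabla u,\nabla u).\]
This gives $\D(y_+^4) \geq -Cy_+^2$ and $\D(\rho^4) \geq -C\rho^2$. Since the square root is concave, the function $\Theta = (y_+^4+\rho^4)^{\frac{1}{2}}$ satisfies
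\[\D\Theta \geq -C, \qquad |\nabla\Theta|^2 \leq C\Theta.\]
Moreover, $\Theta$ is comparable to $|x|^2+\rho^2$.

We put $\Phi = \Theta + C_0(t-s)$. If $C_0$ is large, then $\D\Phi \geq C_0-C \geq 0$ and $\D(\Phi^2) \geq 2(C_0-C)\Phi - C\Theta \geq 0$. The upper bound for $\Phi$ follows from (\ref{rho.growth}). \\

\begin{corollary}
\label{max.principle}
Let $s \leq -1$. Suppose that $\D u \leq 0$ for $t \in [s,0]$, and that $u$ is bounded from above by a multiple of $1+|x|^2$. If $u \leq 0$ at time $s$, then $u \leq 0$ for all $t \in [s,0]$.
\end{corollary}

\textbf{Proof.}
For $\varepsilon>0$, the function $u-\varepsilon\Phi^2-\varepsilon(t-s)$ is a strict subsolution. It is negative at time $s$ and outside a compact set, hence it is nonpositive. We now let $\varepsilon \to 0$. \\

\section{Proof of self-similarity}
\label{translation}

In this section, $\sigma$ denotes a solution of $\D\sigma=0$, defined for $t \leq 0$, such that
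\begin{equation}
\label{growth}
|\sigma(x,t)| \leq C_\sigma \, (1+|x|+|t|^{\frac{1}{2}})
\end{equation}
for some constant $C_\sigma$. We write
\[P_K(t) = \{x \in M_t: |x| \leq K|t|^{\frac{1}{2}}\},\]
where $K$ is always so large that this set is nonempty.

\begin{lemma}
\label{harnack}
Given $K$, there is a constant $A$ such that
\[\sup_{P_K(2t)} \sigma \leq A \inf_{P_K(t)} \sigma\]
whenever $\sigma \geq 0$ and $-t$ is sufficiently large.
\end{lemma}

\textbf{Proof.}
Otherwise, there are times $t_j \to -\infty$ and nonnegative solutions $\sigma_j$ which violate the inequality with $A=j$. We rescale by $R_j = |t_j|^{\frac{1}{2}}$ and pass to a limit, using Proposition \ref{blowdown}. The limit has $V>0$, so it is not a slab, and its boundary is connected at each time. The coefficients of the rescaled operators $\D$ converge smoothly. By connectedness, the parts of $\{|x| \leq 2K\}$ at times $-2$ and $-1$ can be joined by Harnack chains of bounded length inside a fixed compact set. The Harnack inequality for linear parabolic equations then gives a contradiction. \\

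\begin{lemma}
\label{lower}
There is a constant $K_1$ with the following property. If $\sigma \geq 0$, $K \geq K_1$, $s \leq \min\{t,-1\}$, and $x \in M_t$ satisfies $|x|^2 \leq |s|$, then
\[\sigma(x,t) \geq \frac{1}{2} \inf_{P_K(s)} \sigma.\]
\end{lemma}

\textbf{Proof.}
Let $m = \inf_{P_K(s)} \sigma$. At time $s$, we have $\Phi \geq cK^2|s|$ outside $P_K(s)$. Therefore,
\[\sigma \geq m \, \Big( 1 - \frac{\Phi}{cK^2|s|} \Big)\]
on $M_s$. By Corollary \ref{max.principle}, this inequality persists. Since $\Phi(x,t) \leq C|s|$, the assertion holds if $K$ is large. \\

We measure the size of $\sigma$ at time $t \leq -1$ by
\[N(t) = \sup_{x \in M_t} \frac{|\sigma(x,t)|}{1+|x|^2/|t|}.\]
By (\ref{growth}), $N(t) \leq 3C_\sigma |t|^{\frac{1}{2}}$. The next result shows that the contribution of the distant parts of the hypersurface improves from one scale to the next.

\begin{proposition}
\label{scale.improvement}
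For all large $L$ and all $t \leq -1$, we have
\[N(t) \leq \sup_{P_{\sqrt{L}}(Lt)} |\sigma| + \frac{C}{L} \, N(Lt),\]
where $C$ does not depend on $L$.
\end{proposition}

\textbf{Proof.}
Let $s=Lt$, and let $S$ be the supremum on the right hand side. At points of $M_s$ outside $P_{\sqrt{L}}(s)$, we have
\[|\sigma| \leq 2N(s) \, \frac{|x|^2}{|s|} \leq 2N(s) \, \frac{|x|^4}{Ls^2}.\]
Hence both inequalities
\[|\sigma| \leq S + CN(s) \, \frac{\Phi}{|s|}, \qquad |\sigma| \leq S + CN(s) \, \frac{\Phi^2}{Ls^2}\]
hold on all of $M_s$. By Proposition \ref{Phi} and Corollary \ref{max.principle}, they hold on $M_t$. If $|x|^2 \leq |s|$, the second one gives $|\sigma(x,t)| \leq S+CL^{-1}N(s)$. If $|x|^2 \geq |s|$, the first one gives $|\sigma(x,t)| \leq S+CL^{-1}N(s) \, |x|^2/|t|$. \\

\begin{theorem}
\label{liouville}
Every nonnegative solution of $\D\sigma=0$ which satisfies (\ref{growth}) is constant.
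\end{theorem}

\textbf{Proof.}
After subtracting a constant, we may assume that the infimum of $\sigma$ over space-time is $0$. Fix $L \geq K_1^2$ so large that the factor $C/L$ in Proposition \ref{scale.improvement} is at most $(2\sqrt{L})^{-1}$. Let $K=\sqrt{L}$ and $S(s) = \sup_{P_K(s)} \sigma$.

For any point $(x,t)$, Lemmas \ref{harnack} and \ref{lower} imply
\[\limsup_{s \to -\infty} S(s) \leq 2A \, \sigma(x,t).\]
Since $\inf \sigma = 0$, it follows that $S(s) \to 0$ as $s \to -\infty$.

We next iterate Proposition \ref{scale.improvement}. This gives
\[N(t) \leq \sum_{i=0}^{k-1} 2^{-i} S(L^{i+1}t) + (2\sqrt{L})^{-k} N(L^kt).\]
The last term is at most $2^{-k} \cdot 3C_\sigma |t|^{\frac{1}{2}}$. Letting $k \to \infty$, we obtain $N(t) \leq 2\sup_{s \leq t} S(s)$. Thus $N(s) \to 0$ as $s \to -\infty$.

Finally, Corollary \ref{max.principle} gives
\[\sigma(x,t) \leq N(s) \, \Big( 1+\frac{C\Phi(x,t)}{|s|} \Big) \leq CN(s) \, \Big( 1+\frac{|x|^2}{|s|} \Big)\]
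for $s \leq \min\{t,-1\}$. We fix $(x,t)$ and let $s \to -\infty$. This shows that $\sigma=0$. \\

\textbf{Proof of Theorem \ref{main.1}.}
Since $\Omega_0$ is noncompact, it contains a ray. Let $e$ be its unit direction. The ray lies in $\Omega_t$ for all $t \leq 0$, so $\langle \nu,e \rangle \leq 0$ everywhere. The function $\sigma = -\langle \nu,e \rangle/V$ solves $\D\sigma=0$ and satisfies $0 \leq \sigma \leq \rho$. By (\ref{rho.growth}) and Theorem \ref{liouville}, it is a constant $\sigma_0$.

If $\sigma_0=0$, then $e$ is tangent to $M_0$ everywhere, and $\Omega_0$ contains a line. Hence $\sigma_0>0$. With $v = e/\sigma_0$, the normal velocity of the flow is $-V = \langle v,\nu \rangle$. Therefore $M_t-tv$ is independent of $t$. \\

\section{Asymptotic analysis of translating solutions in $\R^3$}
\label{asymptotics}

From now on, we assume $n=2$ and $Q(-\nu)=Q(\nu)$. These assumptions do not depend on the choice of orthonormal coordinates. By scaling, it suffices to prove Theorem \ref{main.2} for $v=e_3$. We denote points in $\R^3$ by $(x,z)$, where $x \in \R^2$.

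Let $\nu = (\cos\vartheta,\sin\vartheta,0)$, $\tau = (-\sin\vartheta,\cos\vartheta,0)$, and $\Psi(\vartheta) = Q(\nu)(\tau,\tau)$. The function $\Psi$ is positive and $\pi$-periodic. A product $\Gamma_t \times \R$ is a solution if and only if the curves $\partial\Gamma_t$ move inward with speed $\Psi\kappa$, where $\kappa$ is the curvature and $\vartheta$ is the normal angle. We call this the planar flow. It is the case $n=1$ of (\ref{flow}). We use the following result.

\begin{theorem}[Gage \cite{Gage}]
\label{gage}
There is a smooth, positive, $\pi$-periodic function $\gamma$ with $\gamma(\gamma+\gamma'')=\Psi$. Let $W$ be the convex body with support function $\gamma$, and put
\[I(\Gamma) = \frac{1}{4|W| \, |\Gamma|} \, \Big( \int_{\partial\Gamma} \gamma \Big)^2.\]
Under the planar flow, every smooth, closed, strictly convex curve shrinks to a point in finite time. The ratio $I$ is nonincreasing, and tends to $1$ at the final time.
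\end{theorem}

By Minkowski's inequality, $I \geq 1$ for every convex body, with equality only for homothetic copies of $W$. An upper bound for $I$ gives an upper bound for the ratio of diameter and inradius. The sets $(-2t)^{\frac{1}{2}} W$ solve the planar flow, and every compact solution loses area at the rate $\int_0^{2\pi} \Psi = 2|W|$. We denote by $\|\cdot\|$ the norm with unit ball $W$.

\begin{proposition}
\label{planar}
Let $\Gamma_t$ be a convex ancient solution of the planar flow. Suppose that it is noncollapsed, or that it is compact with $\sup_t I(\Gamma_t) < \infty$. Then $\Gamma_t = p+(2(T-t))^{\frac{1}{2}} W$ for some $p$ and $T$.
\end{proposition}

\textbf{Proof.}
In the noncollapsed case, we normalize as in Section \ref{estimates}. For $t \leq -1$, we have $\kappa \geq c \, (|x|+|t|^{\frac{1}{2}})^{-1}$, and the curve contains a point with $|x| \leq C|t|^{\frac{1}{2}}$. The total curvature is at most $2\pi$. Integrating the lower bound for $\kappa$, we see that the whole curve lies in a disk of radius $C|t|^{\frac{1}{2}}$. By Proposition \ref{blowdown}, $I(\Gamma_t)$ is bounded. It therefore suffices to treat the second case.

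The curves are strictly convex by the strong maximum principle. We continue the flow until it shrinks to a point $p$ at a time $T$. Then $|\Gamma_t| = 2|W|(T-t)$. By Corollary \ref{compactness}, a sequence of blow-downs about $(p,T)$ converges smoothly to a compact solution which shrinks to a point. On this limit, $I$ is constant and equal to $\lim_{t \to -\infty} I(\Gamma_t)$. By Theorem \ref{gage}, this constant is $1$. Hence $I(\Gamma_t)=1$ for all $t$. Thus each $\Gamma_t$ is homothetic to $W$, and the equation shows that its center does not move. \\

\begin{proposition}
\label{paraboloid}
Suppose that $\Omega+te_3$ is a convex, noncollapsed solution. Then $\Omega$ is the epigraph of a smooth convex function $f: \R^2 \to \R$, and $a^{ij}(Df) f_{ij}=1$. As $R \to \infty$, the flows $R^{-1}(\Omega+R^2te_3)$, $t<0$, converge in $C_{\text{\rm loc}}^\infty$ to $(-2t)^{\frac{1}{2}} W \times \R$, and
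\[R^{-2} f(Rx) \to \tfrac{1}{2} \|x\|^2 \quad \text{in $C_{\text{\rm loc}}^1(\R^2)$.}\]
\end{proposition}

\textbf{Proof.}
Since $-\langle \nu,e_3 \rangle = V > 0$, the set $\Omega$ is the epigraph of a smooth convex function $f$ on an open convex set. Consider any limit given by Proposition \ref{blowdown}. On the rescaled flows, $V = -R \, \langle \nu,e_3 \rangle$ is locally bounded. Hence the limit has the form $\Gamma_t \times \R$. By Proposition \ref{planar}, $\Gamma_t = p+(2(T-t))^{\frac{1}{2}} W$. As $t \to 0$, the curvature at the point closest to the origin tends to infinity, so $T=0$. Since $0 \in \Gamma_t$, we have $p=0$. Thus the limit does not depend on the sequence.

In particular, for each $t<0$, the convex sets $\{x: R^{-2}f(Rx) \leq -t\}$ converge to $(-2t)^{\frac{1}{2}} W$. Hence $f$ is defined on all of $\R^2$, and $R^{-2}f(Rx) \to \frac{1}{2}\|x\|^2$ locally uniformly. The functions are convex and the limit is $C^1$, so the gradients converge locally uniformly as well. \\

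\section{The neck improvement theorem}
\label{improvement}

Let $\omega(\vartheta)$ be the point of $\partial W$ with outward normal $(\cos\vartheta,\sin\vartheta)$. We use coordinates $x = r\omega(\vartheta)$ on $\R^2 \setminus \{0\}$, so that $r=\|x\|$. Let
\[\mathcal{L}\psi = \Psi^{-1} (\gamma^2\psi')'.\]
This operator acts on $2\pi$-periodic functions, and is self-adjoint with respect to $\Psi \, d\vartheta$. The following lemma is an infinitesimal form of the planar logarithmic Brunn--Minkowski inequality (cf. \cite{BLYZ}).

\begin{lemma}
\label{spectrum}
The first three eigenvalues of $-\mathcal{L}$ are $0,1,1$, with eigenfunctions $1$, $\gamma^{-1}\cos\vartheta$, $\gamma^{-1}\sin\vartheta$. The next eigenvalue $\lambda$ is strictly greater than $2$.
\end{lemma}

\textbf{Proof.}
Direct calculation shows that these are eigenfunctions with the stated eigenvalues. The coefficients of $\mathcal{L}$ are $\pi$-periodic. By the oscillation theory for periodic equations (\cite{Eastham}, Chapters 2 and 3), the eigenvalues satisfy $\lambda_0 < \lambda_1 \leq \lambda_2 < \lambda_3 \leq \lambda_4 < \ldots$. Moreover, the eigenfunctions for $\lambda_{2m-1}$ and $\lambda_{2m}$ have exactly $2m$ zeros and satisfy $\psi(\vartheta+\pi) = (-1)^m \psi(\vartheta)$. Hence $\lambda_1=\lambda_2=1$, and $\lambda=\lambda_3$ has a $\pi$-periodic eigenfunction $\psi$ with $\int \Psi\psi = 0$.

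Let $\vartheta_0$ be a point where $|\psi|$ is maximal. On $[\vartheta_0,\vartheta_0+\pi]$, the function $\gamma^{-1}\sin(\vartheta-\vartheta_0)$ is a positive Dirichlet eigenfunction, so the first Dirichlet eigenvalue is $1$. Integrating over this interval, we find
\[\lambda \int \Psi\psi^2 = \int \gamma^2 (\psi')^2 \geq \int \Psi \, (\psi-\psi(\vartheta_0))^2 = \int \Psi\psi^2 + \psi(\vartheta_0)^2 \int \Psi.\]
Since $\psi^2$ is not constant, the right hand side exceeds $2\int \Psi\psi^2$. \\

We fix two functions $f_1$ and $f_2$ as in Proposition \ref{paraboloid}.

\begin{definition}
We say that $f_1$ and $f_2$ are $\varepsilon$-close at scale $R$ if there exist $a \in \R$ and $b \in \R^2$ with $|b| \leq R$ such that
\[|f_1(x)-f_2(x+b)-a| \leq \varepsilon R^2 \quad \text{whenever $\|x\| \leq R$.}\]
\end{definition}

\begin{theorem}[Neck Improvement Theorem]
\label{neck}
There exist $\theta \in (0,1)$, $\varepsilon_1>0$, and $R_1$ such that the following holds for $R \geq R_1$ and $0 < \varepsilon \leq \varepsilon_1$. If $f_1$ and $f_2$ are $\varepsilon$-close at scale $R$, then they are $\frac{\varepsilon}{2}$-close at scale $\theta R$.
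\end{theorem}

\textbf{Proof.}
The number $\theta$ depends only on $W$, and will be chosen in Step 3. Suppose that the assertion fails for sequences $R_j \to \infty$ and $\varepsilon_j \to 0$. Let $a_j$ and $b_j$ be as in the definition, and put
\[F_j(x) = R_j^{-2} f_1(R_jx), \quad G_j(x) = R_j^{-2} \big( f_2(R_jx+b_j)+a_j \big), \quad w_j = \frac{F_j-G_j}{\varepsilon_j}.\]
Then $|w_j| \leq 1$ on $\{r \leq 1\}$.

\textit{Step 1:} The sequences $b_j/R_j$ and $a_j/R_j^2$ are bounded. By Proposition \ref{paraboloid}, any subsequential limits $\bar{b}$ and $\bar{a}$ satisfy $\frac{1}{2}\|x\|^2 = \frac{1}{2}\|x+\bar{b}\|^2+\bar{a}$ for $\|x\| \leq 1$. This forces $\bar{b}=0$ and $\bar{a}=0$. Hence $F_j$ and $G_j$ both converge to $\frac{1}{2}r^2$ in $C_{\text{\rm loc}}^1$. Moreover, the graphs of $R_j(F_j+t)$ and $R_j(G_j+t)$ are solutions of (\ref{flow}), and both converge smoothly to the cylinder $\{r = (-2t)^{\frac{1}{2}}\}$ for $t<0$.

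\textit{Step 2:} We write these two flows locally as $r = r_j(\vartheta,z,t)$ and $r = \tilde{r}_j(\vartheta,z,t)$. Thus
\[F_j(r_j\omega) = R_j^{-1}z-t = G_j(\tilde{r}_j\omega).\]
Let $\psi_j = \varepsilon_j^{-1}(r_j-\tilde{r}_j)$. Since $\varepsilon_j w_j(r_j\omega) = G_j(\tilde{r}_j\omega)-G_j(r_j\omega)$, the mean value theorem gives
\begin{equation}
\label{conversion}
w_j(r_j\omega) = -\big( (-2t)^{\frac{1}{2}}+o(1) \big) \, \psi_j
\end{equation}
locally uniformly for $-\frac{1}{2}<t<0$. In particular, $\psi_j$ is locally bounded there.

The functions $r_j$ and $\tilde{r}_j$ solve the same quasilinear parabolic equation. Hence $\psi_j$ solves a linear parabolic equation, whose coefficients converge smoothly to those of the linearization at the cylinder. After passing to a subsequence, $\psi_j$ converges smoothly to a solution $\psi$ of the linearized equation. Since $\psi_j(\vartheta,z,t) = \psi_j(\vartheta,0,t-R_j^{-1}z)$, the limit does not depend on $z$.

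The support function $u$ of a solution of the planar flow satisfies $u_t = -\Psi/(u+u'')$. A variation $\psi$ of the coordinate $r$ changes the support function by $\gamma\psi$ to first order. Linearizing at $u = (-2t)^{\frac{1}{2}}\gamma$, we obtain
\[\psi_t = \frac{1}{(-2t)} \, (\mathcal{L}\psi+\psi).\]
By (\ref{conversion}), $w_j$ converges locally uniformly on $\{0<r<1\}$ to the function $w = -r \, \psi(\vartheta,-\frac{1}{2}r^2)$. This function satisfies $|w| \leq 1$ and
\[r \, \partial_r w = -\mathcal{L}w.\]

\textit{Step 3:} We expand $w$ in eigenfunctions of $\mathcal{L}$. The component with eigenvalue $\lambda_i$ is a multiple of $r^{\lambda_i}$. The gradient of $\frac{1}{2}r^2$ is $r\gamma^{-1}(\cos\vartheta,\sin\vartheta)$, so the components with eigenvalue $1$ come from translations. By Lemma \ref{spectrum}, there exist $a \in \R$ and $b \in \R^2$ such that
\[\big| w-a-\langle b,D(\tfrac{1}{2}r^2) \rangle \big| \leq C_* r^\lambda\]
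for $0<r \leq \frac{1}{2}$, where $C_*$ depends only on $W$. Since $\lambda>2$, we can choose $\theta \leq \frac{1}{2}$ such that $C_*\theta^\lambda \leq \frac{1}{4}\theta^2$.

\textit{Step 4:} Let $\tilde{G}_j(x) = G_j(x+\varepsilon_jb)+\varepsilon_ja$. By Steps 1--3, we have
\[|F_j-\tilde{G}_j| \leq \tfrac{1}{2}\varepsilon_j\theta^2\]
on the curve $\{r=\theta\}$ if $j$ is large. Up to scaling, $F_j$ and $\tilde{G}_j$ are solutions of $a^{kl}(Df) f_{kl}=1$. Their difference therefore solves a linear elliptic equation with no term of order zero. By the maximum principle, the inequality holds on the whole cap $\{r \leq \theta\}$. The new translation vector $b_j+\varepsilon_jR_jb$ has length $o(R_j)$. Hence $f_1$ and $f_2$ are $\frac{\varepsilon_j}{2}$-close at scale $\theta R_j$ for large $j$, contrary to our assumption. \\

\begin{corollary}
\label{uniqueness}
The graphs of $f_1$ and $f_2$ differ by a translation.
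\end{corollary}

\textbf{Proof.}
Fix $R \geq R_1$. By Proposition \ref{paraboloid}, $f_1$ and $f_2$ are $\varepsilon_1$-close at scale $\theta^{-i}R$ for all large $i$. Applying Theorem \ref{neck} $i$ times, we see that they are $2^{-i}\varepsilon_1$-close at scale $R$. Letting $i \to \infty$, we find $a$ and $b$ such that $f_1(x) = f_2(x+b)+a$ for $\|x\| \leq R$. If $R$ is large, $a$ and $b$ are determined by the minimum values of $f_1$ and $f_2$ and by the compact sets on which these are attained. Hence they do not depend on $R$. \\

\section{Existence of bowl solitons}
\label{existence}

It remains to construct a convex, noncollapsed translator with velocity $e_3$. By a slice, we mean the intersection of a set with a horizontal plane. We begin with an outer barrier.

\begin{lemma}
\label{outer}
Let $\Omega_t$, $t>s$, be a convex solution. Suppose that the sets $\Omega_t \cap \{z \leq z_0+2\Lambda R\}$ lie in a fixed compact subset of $\{|x| \leq R\}$. Then the slice of $\Omega_{s+2\Lambda R^2}$ at height $z_0$ is empty.
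\end{lemma}

\textbf{Proof.}
Let $u = |x|^2-\frac{1}{2}\Lambda^{-2}(z-z_0)^2+\Lambda^{-1}(t-s)$. Each tangent plane contains a horizontal unit vector, so (\ref{ambient}) gives $(\partial_t-Q^{ij}\nabla_i\nabla_j)u \leq 0$. In the region $z \leq z_0+2\Lambda R$, $s < t \leq s+2\Lambda R^2$, we have $u \leq R^2$ on the parabolic boundary, and hence everywhere. At a point of $M_{s+2\Lambda R^2}$ with $z=z_0$, we would have $u \geq 2R^2$. So there is no such point, and the slice, being compact, is empty. \\

For $k \geq 1$, let $u_k$ be the Lipschitz solution of (\ref{graph}) with $u_k(x,0) = k\|x\|$. The gradient bound is preserved, so the equation is uniformly parabolic and $u_k$ is smooth for $t>0$. By the comparison and convexity theorems of \cite{GGIS}, which apply to Lipschitz data for equations that are linear in the Hessian, $u_k$ is unique and convex in $x$. By uniqueness, the epigraphs $E_t^k$ of $u_k(\cdot,t)$ satisfy $E_t^k = \sqrt{t} \, E_1^k$. Hence $V = -\frac{1}{2}\langle X,\nu \rangle$ at each point $X \in \partial E_1^k$.

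We record two properties of the slices $S^k(z,t)$ of $E_t^k$, where $z>0$.
\begin{itemize}
\item[(a)] For $t \leq 1$, the slice $S^k(z,t)$ is homothetic to $S^k(z/\sqrt{t},1)$.
\item[(b)] By (\ref{balls}), $\{\|x\| \leq z/k-C\sqrt{t}\} \subset S^k(z,t) \subset \{\|x\| \leq z/k\}$.
\end{itemize}
In particular, $I(S^k(z,1)) \to 1$ as $z \to \infty$.

Let $X_k = (x_k,z_k)$ be a lowest point of $E_1^k$, and let $\mu_k = z_k/2$ be the speed at this point. Lemma \ref{outer} with $R = (2\Lambda)^{-\frac{1}{2}}$ gives $z_k \geq ck$ for large $k$. Moreover, $\|x_k\| \leq z_k/k$. We consider the rescaled flows
\[\Omega_t^k = \mu_k \, \big( E_{1+t/\mu_k^2}^k-X_k \big), \qquad t>-\mu_k^2.\]
The origin is a lowest point of $\Omega_0^k$, and $V=1$ there. For $t \geq 0$, the lowest points of $\Omega_t^k$ have height at most $t$. At a point $Y \in \partial\Omega_0^k$, we have
\begin{equation}
\label{almost.translator}
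V = -\Big\langle \frac{X_k}{z_k}+\frac{Y}{2\mu_k^2},\nu \Big\rangle,
\end{equation}
and $X_k/z_k \to e_3$ and $\mu_k \to \infty$ as $k \to \infty$.

\begin{lemma}
\label{round.slices}
There is a constant $A_0$ such that, for all large $k$, each slice of $\Omega_0^k$ with area at least $A_0$ satisfies $I \leq 2$.
\end{lemma}

\textbf{Proof.}
Suppose not. Along a sequence $k \to \infty$, let $h_k$ be the greatest height at which $I=2$, and let $R_k^2$ be the area of the slice at that height. Then $R_k \to \infty$. We move the point $(0,h_k)$ to the origin and rescale by $R_k^{-1}$. The new flows are defined for $t>-T_k$, where $T_k = \mu_k^2/R_k^2$. We may assume that $T_k \to T \in [0,\infty]$. At time $0$, the slice at height $0$ contains the origin, has area $1$, and satisfies $I=2$. By (a), the slices at this height satisfy $I \leq 2$ at all earlier times.

If $T=0$, then (b) shows that the ratio $I$ of the slice at time $0$ tends to $1$, which is false. Hence $T>0$. The slice at time $0$ is uniformly bounded and contains a disk of radius $c$. Since our sets are epigraphs, Corollary \ref{compactness} gives a smooth limit on $(-T,0]$. The lowest point at time $0$ lies on the vertical axis and has speed $R_k \to \infty$. By Lemma \ref{interior}, it moves off to infinity. Thus the limit contains the vertical axis, and has the form $\Gamma_t \times \R$. Here $\Gamma_0$ is compact and $I(\Gamma_0)=2$.

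For each $t \in (-T,0]$, the slices which converge to $\Gamma_t$ are uniformly bounded. Indeed, they contain the origin and satisfy $I \leq 2$. If they were unbounded, $\Gamma_t$ would contain a sector, and (\ref{balls}) would contradict the compactness of $\Gamma_0$. Hence $\Gamma_t$ is compact and $I(\Gamma_t) \leq 2$.

If $T=\infty$, Proposition \ref{planar} gives $I(\Gamma_0)=1$. If $T<\infty$, then (b) shows that $\Gamma_t$ converges to a homothetic copy of $W$ as $t \to -T$. Comparison with homothetically shrinking solutions again gives $I(\Gamma_0)=1$. In both cases we have a contradiction. \\

\begin{proposition}
\label{limit}
A subsequence of the sets $\Omega_0^k$ converges smoothly to a convex set $\Omega \subset \{z \geq 0\}$ such that $\Omega+te_3$ is a solution with $V>0$. The slices of $\Omega$ are compact. As the height tends to infinity, their area tends to infinity, and they eventually satisfy $I \leq 2$.
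\end{proposition}

\textbf{Proof.}
The lowest slice of $\Omega_0^k$ has area zero, since $V>0$ on it. Let $h_k$ be the height at which the slice has area $A_0$. By Lemma \ref{round.slices}, this slice and all lower ones lie in $\{|x| \leq R_0\}$, where $R_0$ does not depend on $k$. If $h_k \geq 2\Lambda R_0^2+2\Lambda R_0$, then Lemma \ref{outer} shows that $\Omega_t^k$ misses the plane $\{z=t\}$ for $t = 2\Lambda R_0^2$. This is impossible, so $h_k$ is bounded.

Consequently, along a subsequence, the sets $\Omega_0^k$ contain a fixed ball and converge smoothly to a convex set $\Omega$. By (\ref{almost.translator}), $V = -\langle \nu,e_3 \rangle$ on $\partial\Omega$. Hence $\Omega+te_3$ is a solution. Since $V=1$ at the origin, the strong maximum principle gives $V>0$.

At a fixed height above $\sup_k h_k$, the slices of $\Omega_0^k$ satisfy $I \leq 2$. If they were unbounded, $\Omega$ would contain a cone with nonempty interior. Lemma \ref{interior}, applied to larger and larger balls in this cone, would give $V=0$ at the origin. Hence the corresponding slice of $\Omega$ is compact and satisfies $I \leq 2$. Finally, if the areas of these slices were bounded, $\Omega$ would lie in a vertical cylinder. By Lemma \ref{outer}, $\Omega+te_3$ would then be empty for some $t$, which is absurd. \\

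\begin{proposition}
\label{noncollapsed}
The solution $\Omega+te_3$ is noncollapsed.
\end{proposition}

\textbf{Proof.}
For $Y \in \partial\Omega$, let $\delta(Y)$ be the radius of the largest ball in $\Omega$ which touches $\partial\Omega$ at $Y$. Suppose that $\delta(Y_j)V(Y_j) \to 0$. Then $Y_j$ leaves every compact set, so the area $R_j^2$ of the slice through $Y_j$ tends to infinity. We move $Y_j$ to the origin and rescale the flow by $R_j^{-1}$. For $t \leq 0$, the slices at height $0$ satisfy $I \leq 2$, and at time $0$ they have area $1$. By Corollary \ref{compactness}, we may pass to a smooth ancient limit.

Since $V = -R_j \langle \nu,e_3 \rangle$ is locally bounded, the limit has the form $\Gamma_t \times \R$. As in the proof of Lemma \ref{round.slices}, $\Gamma_t$ is compact with $I(\Gamma_t) \leq 2$. By Proposition \ref{planar}, $\Gamma_0$ is homothetic to $W$. Thus the limit has positive speed and an interior tangent ball at the origin. By smooth convergence, the rescaled sets have interior tangent balls of half that radius for large $j$. Hence $\delta(Y_j)V(Y_j)$ is bounded away from $0$, a contradiction. \\

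Propositions \ref{limit} and \ref{noncollapsed} give the existence statement in Theorem \ref{main.2}. Uniqueness follows from Proposition \ref{paraboloid} and Corollary \ref{uniqueness}.

\end{document}
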